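\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dg}{\operatorname{dg}}
\newcommand{\hg}{\operatorname{hg}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sing}{\operatorname{Sing}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
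\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Hadamard products and $\cD$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diagonal grade of a power series is one less than the least number of variables of a rational function having it as its diagonal. We prove that this grade is additive under Hadamard products, on each residue class of an explicit modulus. This determines when a Hadamard product of algebraic series is algebraic, which gives the converse of a theorem of Jungen. It also shows that the Hadamard grade of an irrational series is either infinite or equal to its diagonal grade. The proof uses limit mixed Hodge structures and the Mellin transform of $\cD$-modules on the multiplicative group.
\end{abstract}

\maketitle

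\section{Introduction}

Let $f=\sum a_nx^n$ and $g=\sum b_nx^n$ be two power series with complex coefficients. Their Hadamard product is
$$f\odot g=\sum_n a_nb_nx^n.$$
If $f$ is rational and $g$ is algebraic, then $f\odot g$ is algebraic, by a theorem of Jungen \cite{Ju}. The product of two algebraic series can be transcendental, as the elliptic integral $\sum\binom{2n}{n}^2x^n$ shows. It can also be algebraic without either factor being rational: for any algebraic series $u$ we have
$$\left(u(x^2)+\frac{x}{1-x^2}\right)\odot\left(\frac{1}{1-x^2}+xu(x^2)\right)=(1+x)u(x^2).$$
Here Jungen's theorem applies separately to the even and to the odd coefficients. We will prove that every algebraic Hadamard product of algebraic series has an explanation of this kind.

\subsection{Some history}

Over a finite field, algebraic series are closed under Hadamard products \cite{Fu}. In characteristic zero, the transcendence of particular products, such as $\sum\binom{2n}{n}^mx^n$ for $m\geq2$, has been proved from the asymptotics of the coefficients \cite{Fl} or by reduction modulo primes \cite{WS}. As far as we know, no criterion valid for all algebraic series was available, even for two factors.

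Allouche and Mend\`es France \cite{AMF} made the problem quantitative. They defined the \emph{Hadamard grade} $\hg f$ as the least number, possibly infinite, of algebraic series whose product is $f$. The question then becomes when a product of $m$ algebraic series can be written with fewer factors. The asymptotics of such a product involve $m$ values of the gamma function, so the analytic method runs into open problems of transcendence. Rivoal and Roques \cite{RR} used it to bound the grade of hypergeometric series. Most of their bounds depend on the Rohrlich--Lang conjecture, and they are unconditional when results such as the Wolfart--W\"ustholz theorem apply.

A different approach comes from diagonals of rational functions, a class that contains all those products. Christol \cite{Ch83,Ch15} and Deligne \cite{De84} interpreted diagonals as periods over a vanishing torus. This relates the number of variables to the logarithms at the origin in the solutions of the differential equation; precise conjectures on that relation were made by Hassani, Maillard and Zenine \cite{HMZ}. The work closest to ours is that of Harder and Kramer-Miller \cite{HK}. They bound the number of variables from below by the nilpotence of the local monodromy, and so compute grades of many hypergeometric series unconditionally. For instance, they show that $\sum\binom{2n}{n}^mx^n$ has Hadamard grade $m$.

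To use that bound one has to know the minimal differential equation of the product. For hypergeometric factors it can be read from the parameters. For general factors we only know that the product is a solution of the convolution of the corresponding $\cD$-modules. This convolution may be reducible and not semisimple, and a priori the product could come from a small quotient of it. That is the difficulty we deal with here.

\subsection{Some notions on diagonals and $\cD$-modules}

Let $R=\sum c_\nu z^\nu$ be a rational function of $z_0,\ldots,z_k$, regular at the origin. Its diagonal is $\diag R=\sum_nc_{(n,\ldots,n)}x^n$. A series of this form will simply be called a \emph{diagonal}.

\begin{defn}[cf.\ \cite{HK}]
The \emph{diagonal grade}, or grade, $\dg f$ of a diagonal $f$ which is not a polynomial is the least $k$ such that $f$ is the diagonal of a rational function of $k+1$ variables. We give polynomials the grade $-\infty$.
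\end{defn}

Thus $\dg f\leq0$ if and only if $f$ is rational, and $\dg f\leq1$ if and only if $f$ is algebraic \cite{Fu}.

A \emph{progression} will be a residue class $P=r+q\ZZ$ with $q\geq1$, and we write $f_P=\sum_{n\in P}a_nx^n$. Every diagonal satisfies a Fuchsian differential equation (see section \ref{periods}), so the following definition makes sense.

\begin{defn}
For a diagonal $f$, let $\Sing f$ be the finite set of points of $\CC^*$ at which some analytic continuation of $f$ is not holomorphic. We denote by $q(f)$ the least common multiple of the orders of the roots of unity that are quotients of two points of $\Sing f$.
\end{defn}

In particular $q(f)=1$ unless two distinct singular points differ by a root of unity.

We write $\theta=x\,d/dx$ and $\cD=\CC[x^{\pm1}]\langle\theta\rangle$ for the ring of differential operators on $\gm$. Inverting the nonzero polynomials in $\theta$ we get the skew Laurent polynomial ring $\cR=\CC(\theta)\langle x^{\pm1}\rangle$. A \emph{difference module} is an $\cR$-module of finite dimension over $\CC(\theta)$. The functor $\CC(\theta)\otimes_{\CC[\theta]}-$ sends holonomic $\cD$-modules to difference modules; it is the algebraic Mellin transform of Loeser and Sabbah \cite{LS}. It kills the Kummer modules $\cD/\cD(\theta-\alpha)$.

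\subsection{Results and plan of the paper}

Our first result is the converse of Jungen's theorem.

\begin{thm}\label{jungen}
Let $f_1,\ldots,f_m$ be algebraic power series, and let $q$ be a common multiple of the $q(f_i)$. Then $f_1\odot\cdots\odot f_m$ is algebraic if and only if, for every class $P$ modulo $q$, either some $(f_i)_P$ is a polynomial or at most one of the $(f_i)_P$ is irrational.
\end{thm}

It is a particular case of a formula valid for all diagonals, which is the main result of the paper.

\begin{thm}\label{main}
Let $f_1,\ldots,f_m$ be diagonals, and let $q$ be a common multiple of the $q(f_i)$. Then for every class $P$ modulo $q$,
$$\dg\,(f_1\odot\cdots\odot f_m)_P=\sum_{i=1}^m\dg\,(f_i)_P.$$
The grade of $f_1\odot\cdots\odot f_m$ is the maximum of these $q$ sums.
\end{thm}

This also computes the Hadamard grade whenever it is finite.

\begin{cor}\label{grades}\leavevmode
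\begin{enumerate}[i)]
\item If $f$ is an irrational power series with $\hg f<\infty$, then $\hg f=\dg f$.
\item For every diagonal $f$ and $m\geq1$ we have $\dg f^{\odot m}=m\dg f$. If $f$ is algebraic and irrational, then $\hg f^{\odot m}=m$.
\end{enumerate}
\end{cor}

For example, the generating series of the Catalan, Motzkin and Schr\"oder numbers have the singular sets $\{1/4\}$, $\{-1,1/3\}$ and $\{3\pm2\sqrt2\}$. Their Hadamard product therefore has grade three. It is neither a product of two algebraic series nor the diagonal of a rational function of three variables.

Section \ref{weighted} collects some elementary facts on diagonals. In section \ref{periods} we describe the grade by means of periods, and find a simple submodule with a long chain of logarithmic solutions in the $\cD$-module of any irrational diagonal. In section \ref{mellin} the Mellin transform turns this into a property of sequences which is stable under products. In section \ref{proof} we deduce that the graded ring associated with the grade has no zero divisors other than those caused by progressions, and we prove the statements above.

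\section{Weighted diagonals}\label{weighted}

It will be convenient to allow poles at the origin. For $k\geq0$ let $F_k\subset\CC((x))$ be the set of series $x^{-j}\diag R$, where $j\geq0$ and $R$ is a rational function of $k+1$ variables regular at the origin. Put $F_{-1}=\CC[x^{\pm1}]$, and note that $F_0=\CC(x)$.

\begin{lem}\label{elementary}
The $F_k$ form an increasing sequence of $\cD$-submodules of $\CC((x))$, stable under the homotheties $x\mapsto\lambda x$, and $F_0\odot F_k\subset F_k$. A power series belongs to $F_k$ if and only if it is a diagonal of grade at most $k$.
\end{lem}
\begin{proof}
Replacing $z_k$ by $z_kz_{k+1}$ shows that $F_k\subset F_{k+1}$. Multiplication by $x$, the operator $\theta$ and the homotheties are induced by multiplication by $z_0\cdots z_k$, by $z_0\partial_{z_0}$ and by $z_0\mapsto\lambda z_0$. For large $n$, the coefficients of a rational series are given by a finite sum $\sum_\lambda p_\lambda(n)\lambda^n$ with polynomials $p_\lambda$. Its product with $f$ is thus $\sum p_\lambda(\theta)f(\lambda x)$ up to a Laurent polynomial.

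Finally, the operators $R\mapsto(R-R|_{z_i=0})/z_i$ preserve the rational functions regular at the origin. Their composition over all $i$ changes the diagonal $g$ into $(g-g(0))/x$, and the last assertion follows.
\end{proof}

We extend the grade to $\bigcup F_k$ in the obvious way. Since $f_P$ is a linear combination of series $f(\zeta x)$, the lemma gives, for any $q$,
\begin{equation}\label{max}
\dg f=\max_{P\in\ZZ/q\ZZ}\dg f_P.
\end{equation}

\begin{defn}
Let $k\geq1$, let $A=\sum c_\nu z^\nu\in\CC[[z_1,\ldots,z_k]][(z_1\cdots z_k)^{-1}]$ and let $a\in\ZZ_{\geq0}^k$ be nonzero. The \emph{diagonal of weight $a$} of $A$ is $\diag_aA=\sum_{n\in\ZZ}c_{na}x^n\in\CC((x))$. We denote by $G_k$ the span of all the $\diag_aA$ with $A$ algebraic over $\CC(z_1,\ldots,z_k)$.
\end{defn}

The argument for the second inclusion below is due to Furstenberg \cite{Fu} and Safonov \cite{Saf}. We include it to keep track of the number of variables.

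\begin{prop}\label{safonov}
For $k,l\geq1$ we have $G_k\odot G_l\subset G_{k+l}$ and $G_k\subset F_k$.
\end{prop}
\begin{proof}
The first inclusion follows from $\diag_aA\odot\diag_bB=\diag_{(a,b)}\big(A(z)B(w)\big)$.

For the second, note first that $\diag_aR\in F_k$ if $R$ is a rational function of $k+1$ variables, regular at the origin, and all the $a_i$ are positive. Indeed, the average of $R$ under $\prod\mu_{a_i}$ is of the form $R'(z_0^{a_0},\ldots,z_k^{a_k})$ with $R'$ rational and regular at the origin, and $\diag_aR=\diag R'$.

Now let $A$ be algebraic in $k$ variables. If $M$ is a nonsingular matrix with positive integer entries, the substitution $z^\nu\mapsto z^{M\nu}$, $a\mapsto Ma$ preserves both algebraicity and the weighted diagonal. After one such substitution all the $a_i$ are positive. Multiplying by a power of $z^a$, we can then assume that $A$ is a power series.

Take a polynomial $\Psi(z,y)$ with $\Psi(z,A)=0$ and $\Psi_y(z,A)\neq0$. Make a second substitution, with the rows of $M$ in the interior of the normal cone of one vertex of the Newton polyhedron of $\Psi_y(z,A)$. After it, $\Psi_y(z,A)$ is the product of a monomial $z^\mu$ and a unit. Moreover, each old variable has become a multiple of $t=z_1\cdots z_k$. Hence, fixing $c>\max\mu_i$, we can write $A=A_0+t^cB$, with $A_0$ a polynomial and $B$ a power series divisible by $t$. By Taylor's formula at $A$,
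$$Q(z,y):=t^{-c}z^{-\mu}\,\Psi(z,A_0+t^cy)=(y-B)\,u(z,y),$$
where $u$ is a unit of $\CC[[z,y]]$. In particular $Q$ is a polynomial.

Put $z'=(z_1y,z_2,\ldots,z_k)$. Then $B(z')/y$ is a power series without constant term, so $Q(z',y)/y$ is a polynomial not vanishing at the origin. The rational function
$$R=y^2\,\frac{Q_y}{Q}(z',y)=\sum_{i\geq0}y^{1-i}B(z')^i+y^2\,\frac{u_y}{u}(z',y)$$
is therefore regular at the origin. The sum of its terms in which $y$ and $z_1$ have the same exponent is $B(z')$. Thus $\diag_a(t^cB)=\diag_{(a,a_1)}\big((ty)^cR\big)\in F_k$, and $\diag_aA_0$ is a polynomial.
\end{proof}

\section{Periods of weight zero}\label{periods}

In this section $S$ is a dense open subset of $\gm$. We shrink it whenever necessary, in particular so that all morphisms to $S$ are locally trivial topological fibrations. We take a base point $x_0>0$ close to the origin and put $\Gamma=\pi_1(S,x_0)$.

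For a variety $Z$ over $S$, the symbols $H^i(Z)$ and $H^i_c(Z)$ will denote the cohomology of the \emph{fiber} $Z_{x_0}$ with complex coefficients. Let $T$ be the monodromy around the origin and $N$ the logarithm of its unipotent part; $N$ is a polynomial in $T$. These spaces carry the weight filtration $W$ of the limit mixed Hodge structure at $x=0$. We will use the following properties of it \cite{Sch,SZ,Sai}.

\begin{enumerate}[(W1)]
\item The maps in the long exact sequence of a closed subvariety are strict for $W$, and Poincar\'e duality is a duality of limit mixed Hodge structures.
\item $NW_j\subset W_{j-2}$. If $Z$ is smooth and projective over $S$, then $N^j:\Gr^W_{i+j}H^i(Z)\to\Gr^W_{i-j}H^i(Z)$ is bijective for all $j\geq0$.
\item If the fibers of $Z$ have dimension at most $d$, the weights of $H^i_c(Z)$ lie between $\max(0,2i-2d)$ and $2i$.
\end{enumerate}

Property (W3) comes from the bounds on the Hodge types of a fiber \cite[III, 8.2.4]{DeH}, since the limit Hodge filtration has the same jumps.

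A \emph{family of dimension $d$} will be a smooth morphism $U\to S$, with $U$ affine and fibers of pure dimension $d$. We identify $H^d_c(U)$ with $H_d(U_{x_0},\CC)$. A class $\gamma\in H^d_c(U)$ and a regular relative $d$-form $\omega$ give a period $\int_\gamma\omega$, which is a germ of holomorphic function at $x_0$. The map $\gamma\mapsto\int_\gamma\omega$ is $\Gamma$-equivariant, and periods have moderate growth by the regularity of the Gauss--Manin connection \cite{De70}.

\begin{defn}
We denote by $\cP_d$ the set of convergent Laurent series of the form $\int_\gamma\omega$, where $U$ is a family of dimension $d$ and $\gamma\in W_0H^d_c(U)$.
\end{defn}

Let us describe those classes. Choose a smooth variety $Y$, projective over $\AA^1$ and containing $U$ as the complement of a simple normal crossings divisor $E$. Let $Y_0\subset E$ be the fiber over the origin, and $\Sigma$ the finite set of its points lying on $d+1$ components of $E$.

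Around $p\in\Sigma$ take local equations of those components, and multiply one of them by a root of a suitable unit. We get analytic coordinates $z_0,\ldots,z_d$, algebraic over the field of rational functions, such that $x=z^a$ for some nonzero $a\in\ZZ_{\geq0}^{d+1}$. Write $a=gb$ with $g=\gcd(a_0,\ldots,a_d)$. Near $p$ the fiber $U_x$ has $g$ components $\{z^b=\xi\}$, where $\xi^g=x$, and each one retracts onto a real $d$-torus on which the $|z_i|$ are constant. We call these the \emph{tori at $p$}.

\begin{lem}\label{tori}
The space $W_0H^d_c(U)$ is spanned by the classes of the tori at the points of $\Sigma$.
\end{lem}
\begin{proof}
Let $j:U\to Y$ be the inclusion and $K=\psi_x\mathbf{R}j_*\QQ_U$ the complex of nearby cycles. It underlies a complex of mixed Hodge modules on $Y_0$, and $H^d(Y_0,K)$ computes $H^d(U)$ with its limit structure. At a point $p$ lying on exactly $s$ components of $E$, the situation is \'etale locally monomial. The stalk $\cH^i(K)_p$ is then the $i$-th cohomology of a subgroup $\{z^a=1\}\subset\gm^s$. So it is pure of weight $2i$, and it vanishes for $i\geq s$.

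Outside $\Sigma$ the nonzero stalks have $i\leq d-1$, hence weight $2i\leq i+(d-1)$. Upper bounds for weights can be checked on stalks and are preserved by direct images with compact support \cite[\S\S4.5--4.6]{Sai}. Therefore $H^d_c(Y_0-\Sigma,K)$ has weights at most $2d-1$. The last term of the exact sequence
$$H^d_c(Y_0-\Sigma,K)\lra H^d(Y_0,K)\stackrel{\rho}{\lra}\bigoplus_{p\in\Sigma}\cH^d(K)_p$$
is pure of weight $2d$, so $\ker\rho=W_{2d-1}$. The map $\rho$ is evaluation on the tori. Their classes thus span the annihilator of $W_{2d-1}H^d(U)$, which is $W_0H^d_c(U)$.
\end{proof}

By a \emph{compactification} of a family $U$ we will mean a variety $X$, smooth and projective over $S$, that contains $U$ as a dense open subset.

\begin{lem}\label{descent}
Let $X$ be a compactification of a family $U$ of dimension $d\geq1$, and let $\gamma\in W_0H^d_c(U)$ map to zero in $H^d(X)$. Then any Laurent series of the form $\int_\gamma\omega$ belongs to $\cP_{d-1}$.
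\end{lem}
\begin{proof}
Since $U$ is affine, $D=X-U$ is a divisor. Let $D^\circ$ be a dense affine open subset of $D$, smooth over $S$. The fibers of $Z=D-D^\circ$ have dimension at most $d-2$, so $W_0H^{d-1}(Z)=0$ by (W3). Apply (W1) to the exact sequences
$$H^{d-1}(D)\lra H^d_c(U)\lra H^d(X)\quad\text{and}\quad H^{d-1}_c(D^\circ)\lra H^{d-1}(D)\lra H^{d-1}(Z).$$
We find that $\gamma$ comes from some $\gamma'\in W_0H^{d-1}_c(D^\circ)$. In homological terms, $\gamma$ is up to sign the Leray tube over $\gamma'$. Hence $\int_\gamma\omega=\pm2\pi i\int_{\gamma'}\operatorname{Res}\omega$. The residue lies in the relative algebraic de Rham cohomology of $D^\circ$ in degree $d-1$, and it is represented by a regular form because $D^\circ$ is affine.
\end{proof}

\begin{prop}\label{equal}
For every $k\geq1$ we have $F_k=\cP_{k-1}=G_k$.
\end{prop}
\begin{proof}
By Proposition \ref{safonov} it is enough to show that $F_k\subset\cP_{k-1}\subset G_k$.

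Let $f=x^{-j}\diag R\in F_k$. Remove from $\gm^{k+1}$ the zeros of the denominator of $R$, and map the rest to $\gm$ by $x=z_0\cdots z_k$. This gives a family $U$ of dimension $k$. We can choose $Y$ containing a neighborhood of the origin of $\AA^{k+1}$, which is then a point of $\Sigma$. The torus $\gamma$ at that point lies in $W_0H^k_c(U)$ by Lemma \ref{tori}, and Cauchy's formula gives
$$f=\frac1{(2\pi i)^k}\int_\gamma x^{-j}R\,\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_k}{z_k}.$$
Now $X=\PP^k\times S$ is a compactification of $U$ with $W_0H^k(X)=0$, so $f\in\cP_{k-1}$ by Lemma \ref{descent}.

Next let $f=\int_\gamma\omega\in\cP_d$, with $d=k-1$. In the coordinates at $p\in\Sigma$ write
$$\frac{dx}x\wedge\omega=A_p(z)\,\frac{dz_0}{z_0}\wedge\cdots\wedge\frac{dz_d}{z_d}.$$
The series $A_p=\sum c_\nu z^\nu$ is algebraic, with poles only along the coordinate hyperplanes. On the fibers, $\omega$ is $A_p$ times an invariant form. So the period of $\omega$ over the torus in $\{z^b=\xi\}$ is a constant multiple of $\sum_nc_{nb}\xi^n$. The part of this Puiseux series with integer exponents in $x$ is $\diag_aA_p$. By Lemma \ref{tori}, $f$ is a linear combination of such periods. As $f$ only has integer exponents, it is a linear combination of the $\diag_aA_p$.
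\end{proof}

Let $f=\int_\gamma\omega\in F_k$, and let $V_f$ be the span of its analytic continuations. It is the image of $\CC[\Gamma]\gamma$ under the period map. By moderate growth, $V_f$ is the whole space of solutions of the minimal operator $L_f\in\cD$ of $f$, and this operator is Fuchsian. In particular $\cD f$ is holonomic. We obtain two upper bounds, the second of which is the bound of \cite{HK}.

\begin{cor}\label{upper}\leavevmode
\begin{enumerate}[i)]
\item $F_k\odot F_l\subset F_{k+l}$ for all $k,l\geq0$.
\item If $f\in F_k$ and $k\geq1$, every solution of $L_f$ in $\CC((x))[\log x]$ has degree at most $k-1$ in $\log x$.
\end{enumerate}
\end{cor}
\begin{proof}
The first point follows from Lemma \ref{elementary} and Propositions \ref{safonov} and \ref{equal}. For the second, write $f$ as a period of a family $U$ of dimension $k-1$. By (W2) and (W3), $N^k$ vanishes on $H^{k-1}_c(U)$, and so on $V_f$. The formal solutions converge because $L_f$ is Fuchsian, and $N/2\pi i$ acts on them as the derivative with respect to $\log x$.
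\end{proof}

For the lower bound, logarithmic solutions of $L_f$ would not be enough. We need to find them on a \emph{simple} submodule of $\cD f$.

\begin{prop}\label{simple}
Let $f$ have grade $k\geq1$. Then there exist a simple submodule $\cM\subset\cD f$, not contained in $\CC[x^{\pm1}]$, and a $\CC$-linear map $\Phi:\cM\to\CC((x))[\eps]/(\eps^k)$ such that for all $h\in\cM$,
$$\Phi(h)\equiv h\bmod\eps,\qquad\Phi(xh)=x\Phi(h),\qquad\Phi(\theta h)=(\theta+\eps)\Phi(h).$$
\end{prop}
\begin{proof}
Put $d=k-1$ and write $f=\int_\gamma\omega$, with $U$ a family of dimension $d$ and $\gamma\in W_0H^d_c(U)$. We claim that $V_f$ has a nontrivial irreducible quotient $V_1$ in which the image of $f$ lies in $N^dV_1$. If $d=0$ this is clear: the monodromy of $f$ is finite, and it is nontrivial because $f$ is irrational.

Assume that $d\geq1$ and choose a compactification $X$. Let $V=\CC[\Gamma]\gamma$, and let $V'$ and $\bar V$ be the kernel and the image of $V\to H^d(X)$. By (W2) and (W3), the image $\bar\gamma$ of $\gamma$ lies in $W_0H^d(X)=N^dH^d(X)$. By Deligne's semisimplicity theorem \cite[II, 4.2.6]{DeH}, $\bar V$ is a direct summand of the representation $H^d(X)$. Hence $\bar\gamma\in N^d\bar V$, and we can write
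$$\gamma=N^d\delta+\gamma',\qquad\delta\in V,\quad\gamma'\in V'.$$
The weights of $H^d_c(U)$ are at most $2d$, so $N^d\delta$ lies in $W_0$, and then so does $\gamma'$.

Suppose that the period map sent $V'$ onto $V_f$. The space $V'$ lies in the image of $H^{d-1}(X-U)$, whose weights are between $0$ and $2d-2$. So $N^d$ would vanish on $V'$, and then on $V_f$. The period of $N^d\delta$ would be zero, giving $f=\int_{\gamma'}\omega\in\cP_{d-1}=F_{k-1}$ by Lemma \ref{descent}. This contradicts $\dg f=k$.

The quotient of $V_f$ by the periods of $V'$ is therefore nonzero. Let $V_1$ be an irreducible quotient of it. It is a quotient of $\bar V$, so the image of $f$ lies in $N^dV_1$. That image is nonzero because $f$ generates $V_f$. In particular $V_1$ is nontrivial, and the claim is proved.

We can see $V_f$ as the space of local solutions of the differential module $\CC(x)\cD f$, which has regular singularities. By the Riemann--Hilbert correspondence, the quotient $V_1$ is the space of solutions of a differential submodule $M_1$, and the image of $f$ is the inclusion $\iota:M_1\to\CC((x))$. The module $M_1$ is irreducible and nontrivial, so it contains no nonzero rational function. The holonomic $\cD$-module $M_1\cap\cD f$ is nonzero, and we take for $\cM$ a simple submodule of it.

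Put $\partial=N/2\pi i$. Since $T\iota=\iota$, there is a $v$ in the generalized eigenspace of $T$ for the eigenvalue $1$ with $\partial^dv=\iota$. The solution $v$ takes values in $\CC((x))[\log x]$, where $\partial$ is the derivative with respect to $\log x$. The $\cD$-linear map $\Lambda=\sum_{j=0}^d\eps^{d-j}\partial^jv$ satisfies $\partial\Lambda\equiv\eps\Lambda$ modulo $\eps^k$. Hence $\Phi=\exp(-\eps\log x)\Lambda$ is free of logarithms modulo $\eps^k$, and it has the required properties.
\end{proof}

\section{Mellin transform and pure sequences}\label{mellin}

Let $\cS=\CC((x))/\CC[x^{\pm1}]$. With the product $\odot$, it is the ring of germs at $+\infty$ of complex sequences. The operator $\theta$ acts on it as multiplication by the sequence $(n)_n$, and $x$ acts as the shift $\sigma:(a_n)\mapsto(a_{n-1})$, which is a ring automorphism. So $\cS$ is both a $\CC(\theta)$-algebra and an $\cR$-module.

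Let $\bar F_k\subset\cS$ be the $\CC(\theta)$-span of the germs of $F_k$. These are $\cR$-submodules, with $\bar F_{-1}=0$ and $\bar F_k\odot\bar F_l\subset\bar F_{k+l}$. Each of their elements is killed by a nonzero operator, and so generates a difference module.

We are going to replace $n$ by $n+\eps$ in the recurrences and compare the $\eps$-adic valuations of a solution at the two ends of $\ZZ$. This device is van Hoeij's valuation growth \cite{vH}, a form of the method of Frobenius.

Let $M$ be a $\cD$-module. An \emph{$\eps$-solution} of $M$ is a family of $\CC$-linear maps $\varphi_n:M\to\CC((\eps))$, $n\in\ZZ$, such that
$$\varphi_n(xm)=\varphi_{n-1}(m),\qquad\varphi_n(\theta m)=(n+\eps)\varphi_n(m).$$
In other words, the formal sum $\sum_n\varphi_n(m)x^{n+\eps}$ depends $\cD$-linearly on $m$. Any linear map $\varphi_0$ with $\varphi_0(\theta m)=\eps\varphi_0(m)$ determines an $\eps$-solution, by $\varphi_n(m)=\varphi_0(x^{-n}m)$. Every $\eps$-solution extends uniquely to the Mellin transform of $M$.

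\begin{defn}
Let $k\geq0$. An $\eps$-solution $\varphi$ of a difference module $M$ has \emph{order at least $k$} if for each $m\in M$
$$\varphi_n(m)\in\CC[[\eps]]\ \text{ for }n\gg0,\qquad\varphi_n(m)\in\eps^k\CC[[\eps]]\ \text{ for }n\ll0.$$
Setting $\eps=0$ for large $n$ then gives an $\cR$-linear map $\bar\varphi:M\to\cS$. A germ is \emph{$k$-pure} if it lies in the image of such a map with $M$ semisimple. We denote by $\Pi_k$ the set of $k$-pure germs.
\end{defn}

\begin{lem}\label{product}
Each $\Pi_k$ is an $\cR$-submodule of $\cS$. Moreover, $\Pi_k\odot\Pi_l\subset\Pi_{k+l}$ and $\bar F_0\subset\Pi_0$.
\end{lem}
\begin{proof}
The first assertion follows by taking direct sums. Let $\varphi$ and $\varphi'$ be $\eps$-solutions of $M$ and $M'$ of orders at least $k$ and $l$. Let $x$ act diagonally on $M\otimes_{\CC(\theta)}M'$. Then $m\otimes m'\mapsto\varphi_n(m)\varphi'_n(m')$ is an $\eps$-solution of order at least $k+l$. The tensor category generated by a difference module is the category of representations of a complex algebraic group \cite[\S1.4]{PS}. In characteristic zero a tensor product of semisimple representations is semisimple, by Chevalley's theorem. Hence $M\otimes M'$ is semisimple if $M$ and $M'$ are.

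Finally, $\bar F_0$ is spanned by the germs $(\lambda^n)$ with $\lambda\in\CC^*$. Such a germ comes from $M=\CC(\theta)m$, with $xm=\lambda^{-1}m$ and $\varphi_n(m)=\lambda^n$.
\end{proof}

\begin{prop}\label{existence}
Let $f$ have grade $k\geq0$. Then $\cD f$ contains a series whose germ is nonzero and $k$-pure.
\end{prop}
\begin{proof}
For $k=0$ we can take $f$ itself. For $k\geq1$ let $\cM$ and $\Phi$ be as in Proposition \ref{simple}. The map $\cM\to\cS$ is nonzero, hence injective. So $\cM$ has no torsion over $\CC[\theta]$, and its Mellin transform $M=\CC(\theta)\cM\subset\cS$ is a simple difference module.

The constant term of $\Phi$ is a $\CC[\theta]$-linear map $\cM\to\CC[\eps]/(\eps^k)$, where $\theta$ acts as $\eps$ on the target. Being torsion-free, $\cM$ is flat over $\CC[\theta]$. Thus $\cM/\theta^j\cM$ is free over the Artinian ring $\CC[\theta]/(\theta^j)$ for every $j$, and we can lift our map step by step to $\varphi_0:\cM\to\CC[[\eps]]$.

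Let $\varphi$ be the corresponding $\eps$-solution. For $h\in\cM$, all the $\varphi_n(h)$ lie in $\CC[[\eps]]$, and modulo $\eps^k$ they are the coefficients of $\Phi(h)$. So they are divisible by $\eps^k$ for $n\ll0$, and modulo $\eps$ they are the coefficients of $h$. For $\rho\in\CC(\theta)$ we have $\rho(n+\eps)\in\CC[[\eps]]$ when $|n|$ is large. Therefore the extension of $\varphi$ to $M$ has order at least $k$, and $\bar\varphi$ is the inclusion $M\subset\cS$. Any nonzero $h\in\cM$ has the required property.
\end{proof}

The next statement is the one that needs semisimplicity in the definition of purity.

\begin{prop}\label{exact}
For every $k\geq0$ we have $\Pi_k\cap\bar F_{k-1}=0$.
\end{prop}
\begin{proof}
We can assume that $k\geq1$. Suppose that $s$ is a nonzero element of the intersection. After multiplying it by a polynomial in $\theta$, it is the germ of some $f\in F_{k-1}$. Write $s=\bar\varphi(m)$, with $m\in M$ and $M$ semisimple. Replacing $M$ by a complement of $\ker\bar\varphi$, we can assume that $\bar\varphi$ is injective. Then every operator that kills $s$ also kills $m$.

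If $k=1$, then $f$ is rational, and $s$ is killed by a nonzero polynomial in $x$. So $(\varphi_n(m))_{n\in\ZZ}$ satisfies a recurrence with constant complex coefficients. Its terms lie in $\eps\CC[[\eps]]$ for $n\ll0$, hence for all $n$. This gives $s=0$, a contradiction.

Let $k\geq2$. Only finitely many $\varphi_n(m)$ have a pole, and some of them are units of $\CC[[\eps]]$ because $s\neq0$. So their least valuation is $-c$ for some $c\geq0$. The series
$$y=\sum_{n\in\ZZ}\eps^c\varphi_n(m)x^n\bmod\eps^k$$
belongs to $\CC((x))[\eps]/(\eps^k)$, and it is nonzero modulo $\eps$. Since $L_fm=0$, the operator $L_f$ kills $\exp(\eps\log x)\,y$. The coefficient of $\eps^{k-1}$ in this expression is a solution of $L_f$ of degree exactly $k-1$ in $\log x$. As $f\in F_{k-1}$, this contradicts Corollary \ref{upper}.
\end{proof}

\section{The graded ring and proof of the main results}\label{proof}

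Consider the commutative graded $\CC(\theta)$-algebra
$$\Gr=\bigoplus_{k\geq0}\Gr_k,\qquad\Gr_k=\bar F_k/\bar F_{k-1},$$
with the automorphism induced by $\sigma$. For a progression $P$, let $e_P\in\Gr_0$ be the germ of its indicator function.

Call an element of $\Gr_k$ \emph{pure} if it is represented by a germ in $\Pi_k\cap\bar F_k$. That representative is unique by Proposition \ref{exact}. By Lemma \ref{product}, pure elements are stable under products and under $\cR$, and the $e_P$ are pure.

If $f$ has grade $k\geq0$, we write $[f]$ for its class in $\Gr_k$. By Propositions \ref{existence} and \ref{exact}, the module $\cD[f]$ contains a nonzero pure element. This has two consequences. First, $[f]\neq0$. Second, every nonzero $\cR$-submodule of $\Gr_k$ contains a nonzero pure element, since it contains some $[f]$.

\begin{lem}\label{prime}
Let $P$ be a class modulo $q$. Let $I\subset e_P\Gr_k$ and $J\subset e_P\Gr_l$ be nonzero $\CC(\theta)$-subspaces, stable under $\sigma^{\pm q}$. Then $IJ\neq0$.
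\end{lem}
\begin{proof}
The sum $\bigoplus_{i=0}^{q-1}\sigma^iI$ is an $\cR$-module, so it contains a nonzero pure element. Multiplying this by a suitable $e_{P+i}$ and applying $\sigma^{-i}$, we obtain a nonzero pure element of $I$. The same holds for $J$. Let $u\in\Pi_k$ and $v\in\Pi_l$ be their representatives. By uniqueness they are supported on $P$.

The shifts $\sigma^{jq}v$ are linearly dependent over $\CC(\theta)$, so there is a recurrence $v_n=\sum_{j=1}^c\rho_j(n)v_{n-jq}$ valid for large $n$. Since $v$ is not the zero germ, for every large $n\in P$ one of $v_{n-q},\ldots,v_{n-cq}$ is nonzero. On the other hand, $u_n\neq0$ for infinitely many $n\in P$. Therefore $u\odot\sigma^{jq}v\neq0$ for some $j$. This germ is $(k+l)$-pure, so its class in $\Gr_{k+l}$ is a nonzero element of $IJ$.
\end{proof}

We now pass from stable subspaces to single elements. The argument is modeled on the structure theory of Picard--Vessiot rings of difference equations \cite[Ch.~1]{PS}.

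\begin{prop}\label{domain}
Let $P$ be a progression, and let $u_1,\ldots,u_m\in\Gr$ be homogeneous elements such that $e_{P'}u_i\neq0$ for every $i$ and every progression $P'\subset P$. Then $u_1\cdots u_m\neq0$.
\end{prop}
\begin{proof}
Let $A\subset\Gr$ be the graded $\CC(\theta)$-subalgebra generated by the $\sigma^ju_i$, $j\in\ZZ$. These span a finite-dimensional space, so $A$ is Noetherian. Fix $r\in P$. For each multiple $q$ of the modulus of $P$ we have a proper homogeneous ideal
$$\mathfrak p_q=\{a\in A:\ e_{r+q\ZZ}\,a=0\},$$
and $\mathfrak p_q\subset\mathfrak p_{jq}$ for all $j\geq1$. Choose $q$ with $\mathfrak p_q$ maximal among them, so that all those inclusions are equalities.

The ring $B=A/\mathfrak p_q$ has the automorphism $\tau=\sigma^q$. For every $j$ it embeds in $e_{r+jq\ZZ}\Gr$, compatibly with $\tau^j$. By Lemma \ref{prime}, a product of nonzero homogeneous ideals of $B$ fixed by $\tau^j$ is nonzero.

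Now $B$ has finitely many minimal primes. They are homogeneous and permuted by $\tau$, so some $\tau^j$ fixes each of them. Since $B$ is Noetherian, a product of powers of them is zero. Hence one of them is zero, and $B$ is a domain. No $u_i$ belongs to $\mathfrak p_q$, so neither does their product.
\end{proof}

It remains to check the hypothesis of this proposition, which is where $q(f)$ comes in.

\begin{prop}\label{uniform}
Let $f$ be a diagonal, $q$ a multiple of $q(f)$ and $P$ a class modulo $q$. Then $\dg f_{P'}=\dg f_P$ for every progression $P'\subset P$.
\end{prop}
\begin{proof}
Say that a holonomic $\cD$-module is smooth at $p\in\CC^*$ if it is $\cO$-coherent near $p$. This property passes to sums and subquotients. The module $\cD f$ is smooth at every $p\notin\Sing f$. Indeed, the elements of $\CC(x)\cD f$ all of whose branches are holomorphic at $p$ form a lattice over the local ring of $p$, and it contains every $\theta^if$. So $f$ is killed by a monic operator with coefficients regular at $p$.

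Put $g=f_P$ and $k=\dg g$; we can assume that $k\geq0$. As $g$ is a linear combination of the $f(\eta x)$ with $\eta\in\mu_q$, the module $\cD g$ is smooth outside $Z=\mu_q\cdot\Sing f$. Write $P'=r+jq\ZZ$, and let $\zeta_1=1,\zeta_2,\ldots,\zeta_j$ be representatives of $\mu_{jq}/\mu_q$. Then
$$f_{P'}=\frac1j\sum_{i=1}^j\zeta_i^{-r}g(\zeta_ix).$$
The module $\cD g(\zeta_ix)$ is smooth outside $\zeta_i^{-1}Z$. For $i\geq2$ this set is disjoint from $Z$, by the definition of $q(f)$.

Suppose that $\dg f_{P'}<k$. Then $[g]$ is a linear combination of the $[g(\zeta_ix)]$ with $i\geq2$. So $\cD[g]$ is both a quotient of $\cD g$ and a subquotient of $\bigoplus_{i\geq2}\cD g(\zeta_ix)$. It is therefore smooth on all of $\gm$, with regular singularities at zero and infinity. Such a module is a successive extension of Kummer modules, and hence is $\CC[\theta]$-torsion. But $\Gr_k$ is a vector space over $\CC(\theta)$, so $[g]=0$, which is a contradiction.
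\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If some $(f_i)_P$ is a polynomial, both sides of the formula are $-\infty$. Otherwise let $k_i=\dg\,(f_i)_P$, $u_i=[(f_i)_P]$ and $k=\sum k_i$. For a progression $P'\subset P$, the element $e_{P'}u_i$ is the class of $(f_i)_{P'}$ in $\Gr_{k_i}$, and it is nonzero by Proposition \ref{uniform}.

The series $(f_1\odot\cdots\odot f_m)_P$ belongs to $F_k$ by Corollary \ref{upper}. Its class in $\Gr_k$ is $u_1\cdots u_m$, which is nonzero by Proposition \ref{domain}. So its grade is exactly $k$. The last assertion follows from \eqref{max}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jungen}]
Each $(f_i)_P$ is algebraic. Its grade is $-\infty$ if it is a polynomial, $0$ if it is any other rational series, and $1$ if it is irrational. The product is algebraic if and only if its grade is at most one. By Theorem \ref{main}, this means that $\sum_i\dg\,(f_i)_P\leq1$ for every class $P$ modulo $q$.
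\end{proof}

\begin{proof}[Proof of Corollary \ref{grades}]
Let $f=f_1\odot\cdots\odot f_m$ be irrational, with the $f_i$ algebraic, and put $k=\dg f\geq1$. Corollary \ref{upper} gives $k\leq\hg f$. For the opposite inequality, take $q$ as in Theorem \ref{main}. We claim that for each class $P$ modulo $q$ we can write $f_P=g_{1,P}\odot\cdots\odot g_{k,P}$, with algebraic factors supported on $P$.

We can always add factors $\sum_{n\in P,\,n\geq0}x^n$, so it is enough to use at most $k$. If $f_P$ is a polynomial, one factor suffices. Otherwise Theorem \ref{main} shows that exactly $\dg f_P\leq k$ of the $(f_i)_P$ are irrational, and Jungen's theorem allows us to merge the rational ones with any one factor. This proves the claim. Then $f=g_1\odot\cdots\odot g_k$ with $g_j=\sum_Pg_{j,P}$, and so $\hg f\leq k$.

For the second point, Theorem \ref{main} and \eqref{max} give $\dg f^{\odot m}=\max_Pm\dg f_P=m\dg f$. The statement on the Hadamard grade follows from the first point.
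\end{proof}

\begin{rem}
The factors $g_j$ above have their coefficients in any field containing those of the $f_i$. So Corollary \ref{grades} also holds if the Hadamard grade is defined over a subfield of $\CC$, such as $\QQ$ or $\overline\QQ$.
\end{rem}

\begin{rem}
Theorem \ref{main} implies that if neither of two diagonals is rational on any progression, their product is transcendental. This is false for arbitrary solutions of Fuchsian equations: the series $\sum\binom{2n}{n}^2x^n$ and $\sum\binom{2n}{n}^{-1}x^n$ have the product $(1-4x)^{-1/2}$. Christol's conjecture \cite{Ch15} predicts that every convergent D-finite series with integer coefficients is a diagonal, and it would extend our results to all such series.
\end{rem}

\begin{thebibliography}{HMZ}

\bibitem[AMF]{AMF} J.-P. Allouche and M. Mend\`es France, \emph{Hadamard grade of power series}, J. Number Theory \textbf{131} (2011), 2013--2022.

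\bibitem[Ch83]{Ch83} G. Christol, \emph{Diagonales de fractions rationnelles et \'equations diff\'erentielles}, Groupe de travail d'analyse ultram\'etrique \textbf{10} (1982--83), no.~2, exp.~18.

\bibitem[Ch15]{Ch15} G. Christol, \emph{Diagonals of rational fractions}, Eur. Math. Soc. Newsl. \textbf{97} (2015), 37--43.

\bibitem[De70]{De70} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. \textbf{163}, Springer, 1970.

\bibitem[DeH]{DeH} P. Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57, and \textbf{44} (1974), 5--77.

\bibitem[De84]{De84} P. Deligne, \emph{Int\'egration sur un cycle \'evanescent}, Invent. Math. \textbf{76} (1984), 129--143.

\bibitem[Fl]{Fl} P. Flajolet, \emph{Analytic models and ambiguity of context-free languages}, Theoret. Comput. Sci. \textbf{49} (1987), 283--309.

\bibitem[Fu]{Fu} H. Furstenberg, \emph{Algebraic functions over finite fields}, J. Algebra \textbf{7} (1967), 271--277.

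\bibitem[HK]{HK} A. Harder and J. Kramer-Miller, \emph{On the diagonal and Hadamard grades of hypergeometric functions}, preprint, 2025.

\bibitem[HMZ]{HMZ} S. Hassani, J.-M. Maillard and N. Zenine, \emph{On the diagonals of rational functions: the minimal number of variables (unabridged version)}, arXiv:2502.05543.

\bibitem[vH]{vH} M. van Hoeij, \emph{Finite singularities and hypergeometric solutions of linear recurrence equations}, J. Pure Appl. Algebra \textbf{139} (1999), 109--131.

\bibitem[Ju]{Ju} R. Jungen, \emph{Sur les s\'eries de Taylor n'ayant que des singularit\'es alg\'ebrico-logarithmiques sur leur cercle de convergence}, Comment. Math. Helv. \textbf{3} (1931), 266--306.

\bibitem[LS]{LS} F. Loeser and C. Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. \textbf{66} (1991), 458--503.

\bibitem[PS]{PS} M. van der Put and M. F. Singer, \emph{Galois theory of difference equations}, Lecture Notes in Math. \textbf{1666}, Springer, 1997.

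\bibitem[RR]{RR} T. Rivoal and J. Roques, \emph{Hadamard products of algebraic functions}, J. Number Theory \textbf{145} (2014), 579--603.

\bibitem[Saf]{Saf} K. V. Safonov, \emph{On power series of algebraic and rational functions in $\CC^n$}, J. Math. Anal. Appl. \textbf{243} (2000), 261--277.

\bibitem[Sai]{Sai} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990), 221--333.

\bibitem[Sch]{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem[SZ]{SZ} J. Steenbrink and S. Zucker, \emph{Variation of mixed Hodge structure I}, Invent. Math. \textbf{80} (1985), 489--542.

\bibitem[WS]{WS} C. F. Woodcock and H. Sharif, \emph{On the transcendence of certain series}, J. Algebra \textbf{121} (1989), 364--369.

\end{thebibliography}

\end{document}
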